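\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tS}{\widetilde{\Sigma}}

\title[Rigidity for surfaces without focal points]{Marked length spectrum rigidity for surfaces without focal points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $g$ be a smooth metric on a closed oriented surface of genus $\geq 2$ which either has no focal points or has Anosov geodesic flow. We show that any metric without conjugate points having the marked length spectrum of $g$ is isometric to $g$, by an isometry isotopic to the identity. The main new tool is a convexity inequality for Jacobi fields, which requires neither uniform hyperbolicity nor a sign on the curvature.
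\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Throughout, $\Sigma$ is a closed connected oriented surface of genus $\geq 2$ and all metrics are smooth. A metric has \emph{no conjugate points} if a non-zero normal Jacobi field $J$ with $J(0)=0$ never vanishes again. It has \emph{no focal points} if, in addition, $\frac{\dd}{\dd t}|J(t)|>0$ for $t>0$. It is \emph{Anosov} if its geodesic flow is; this also rules out conjugate points \cite{Kli74}.

Non-positively curved metrics have no focal points, but the curvature of a metric without focal points may change sign \cite{Gul75}. It may do so while the flow fails to be Anosov: start from a non-positively curved surface containing a flat cylinder and, elsewhere, an isolated zero of the curvature, and create a small amount of positive curvature near that zero.

Let $\mc{C}$ be the set of non-trivial free homotopy classes of loops in $\Sigma$. The \emph{marked length spectrum} of $g$ is
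\[
\mc{L}_g:\mc{C}\to(0,\infty),\qquad \mc{L}_g(c):=\min_{\gamma\in c}\ell_g(\gamma).
\]
The rigidity problem, which goes back to Burns and Katok \cite{BK85}, asks whether $\mc{L}_g$ determines $g$. Its natural setting is the class of metrics without conjugate points. We prove the following.

\begin{theorem}\label{theorem:main}
Let $g_1,g_2$ be metrics without conjugate points on $\Sigma$ such that $\mc{L}_{g_1}=\mc{L}_{g_2}$. Assume that $g_1$ has no focal points, or that $g_1$ is Anosov. Then there is a diffeomorphism $\psi$ of $\Sigma$, isotopic to the identity, such that $\psi^*g_2=g_1$.
\end{theorem}

Rigidity was established by Otal \cite{Ota90} in negative curvature and by Croke \cite{Cro90}, whose method also covers conjugate flows in non-positive curvature. Following Fathi \cite{Fat89}, Croke, Fathi and Feldman \cite{CFF92} treated the case where $g_1$ is non-positively curved and $g_2$ has no conjugate points; see \cite{Con18} for cone metrics. Guillarmou, Lefeuvre and Paternain \cite[Theorem 1.1]{GLP25} proved the conclusion of Theorem \ref{theorem:main} when \emph{both} metrics are Anosov. More recently, Cossarini and Sabourau \cite{CS26} compared an Anosov metric with an arbitrary one whose marked length spectrum is at least as large, and obtained an inequality between their areas. For higher dimensions we refer to \cite{Ham99,GL19}.

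Theorem \ref{theorem:main} contains the theorems of \cite{CFF92} and \cite{GLP25} just quoted. The case without focal points is the main part of this paper. It is out of reach of the earlier arguments: those of \cite{Ota90,Cro90,CFF92} use the sign of the curvature in the Gauss--Bonnet formula, while that of \cite{GLP25} needs a smooth conjugacy, which is provided by uniform hyperbolicity. In the Anosov case our contribution is to show that $g_2$ is automatically Anosov, after which we apply \cite{GLP25}. We do not settle the problem for two arbitrary metrics without conjugate points; see Remark \ref{remark:limit}.

If the flows are known to be conjugate, no assumption on $g_2$ is needed.

\begin{corollary}\label{corollary}
Let $g_1$ be a metric on $\Sigma$ which has no focal points or is Anosov, and let $g_2$ be any metric on $\Sigma$. If a homeomorphism conjugates their geodesic flows, preserving time, then $g_1$ and $g_2$ are isometric.
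\end{corollary}

\subsection{Strategy}

Matching endpoints at infinity gives a map $\phi$ from the $g_1$-geodesics to the $g_2$-geodesics of the universal cover. It preserves the Liouville measure, but has no regularity a priori. Suppose that $g_1$ has no focal points. Then the geodesics crossing a given one at a fixed angle are disjoint. This makes $\phi$ monotone in suitable coordinates, hence differentiable almost everywhere (Proposition \ref{proposition:phi}).

Take two geodesics meeting at an angle $\theta$ and slide the second along the first, keeping $\theta$ fixed. The intersection point of their images moves at some speed $T$, whose mean is at most $1$. If we slide the first along the second instead, the image of the first is displaced sideways by an amount $A$, which equals the other speed up to a ratio of sines. The key estimate, Lemma \ref{lemma:key}, says that the mean of $\log(T/A^2)$ is non-positive. Exchanging the two geodesics and averaging over $\theta$, we find that the mean of $\log T$ is non-negative. Thus Jensen's inequality is an equality, and it follows that $\phi$ preserves concurrency.

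The average over pairs of crossing geodesics is taken from Otal \cite{Ota90}, and the idea of comparing Jacobi fields along corresponding geodesics from Croke \cite{Cro90}. Lemma \ref{lemma:key} can be seen as a non-linear version of the fact that surfaces without focal points are $\frac12$-controlled in the sense of \cite{PSU14}.

When $g_1$ is Anosov, we compare the volumes of Bowen balls for the two metrics. This bounds the growth of the Jacobi fields of $g_2$, and then excludes bounded Jacobi fields.

\subsection{Organization of the paper}

Section \ref{section:tools} collects facts on surfaces without conjugate or focal points, and shows in \S\ref{ssection:flat} that flat geodesics are negligible. Section \ref{section:proof} contains the proof of Theorem \ref{theorem:main}. Metrics without focal points are treated in \S\ref{ssection:phi}--\ref{ssection:crossing}, and Anosov metrics in \S\ref{ssection:anosov}.

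\section{Background and preliminary lemmas}\label{section:tools}

\subsection{Geodesics in the universal cover}

Let $g$ be a metric without conjugate points and $\kappa$ its curvature. We write $\varphi_t$ for the geodesic flow on the unit tangent bundle $S\Sigma$, $X$ for its generator, $R_\theta$ for the rotation in the fibers, and $\mu$ for the Liouville probability measure. The geodesic with initial velocity $v$ is $\gamma_v$.

Let $\Gamma:=\pi_1(\Sigma)$ act on the universal cover $\tS$, and let $\partial^2$ be the set of ordered pairs of distinct points of the circle at infinity. The oriented complete geodesics of $\tS$ form a smooth surface $\mc{G}$. Its tangent space at $\gamma$ is the space of solutions of
\[
\ddot J+\kappa(\gamma(t))J=0,
\]
where $J>0$ stands for a displacement to the left. The Wronskian is an area form on $\mc{G}$, and we denote by $m$ the associated measure. On the geodesics crossing a fixed one at time $t$ and angle $\theta$, one has $m=|\sin\theta|\,\dd\theta\,\dd t$. In particular (Crofton's formula), the geodesics crossing a segment of length $\ell$ have measure $4\ell$.

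The following facts are classical, see \cite{Mor24,Gre54,Ebe72,CFF92}.
\begin{enumerate}[label=(G\arabic*)]
\item Geodesics of $\tS$ are minimizing. The endpoint map $e:\mc{G}\to\partial^2$ is continuous, proper and onto. Two geodesics with the same endpoints, possibly for two different metrics without conjugate points, are at a Hausdorff distance bounded in terms of the metrics only.
\item Two geodesics with different images meet if and only if their endpoints are \emph{linked}, that is, are four distinct points which alternate on the circle.
\item There is $C>0$ such that $|\dot J(t)|\leq CJ(t)$ for every Jacobi field which is positive on $(t-1,t+1)$.
\end{enumerate}
By (G2), each fiber of $e$ consists of disjoint geodesics and has a leftmost element. Moreover, the endpoints determine the direction of a crossing, as well as the relative position of two disjoint geodesics whose sets of endpoints differ.

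We use subscripts $1,2$ for the objects attached to $g_1,g_2$. The marked length spectrum enters only through the next result, due to Otal \cite[Th\'eor\`eme 2]{Ota90}; see \cite{CFF92} or \cite[Section 4]{Con18} for this form.

\begin{theorem}\label{theorem:current}
If $g_1,g_2$ have no conjugate points and $\mc{L}_{g_1}=\mc{L}_{g_2}$, then $(e_1)_*m_1=(e_2)_*m_2$ as Radon measures on $\partial^2$.
\end{theorem}

\subsection{Flat geodesics}\label{ssection:flat}

Let $\mc{Z}\subset S\Sigma$ be the closed invariant set of vectors $v$ such that $\kappa$ vanishes identically along $\gamma_v$. We call such geodesics \emph{flat}.

\begin{lemma}\label{lemma:flat}
For every smooth metric on $\Sigma$, one has $\mu(\mc{Z})=0$.
\end{lemma}

In non-positive curvature this is a recent theorem of F.~Rodriguez Hertz, J.~Rodriguez Hertz and Wu \cite{RRW26}, valid in finite regularity. We need it without a sign condition, so we include a proof for smooth metrics. Fourier arguments of this kind have been used for flat cone surfaces and polygonal billiards, see \cite{FM25}.

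\begin{proof}
We use the Fourier decomposition of \cite{GK80}. The $k$-th Fourier mode of a function on $S\Sigma$ is a section of a line bundle $\Omega_k\to\Sigma$. One has $X=\eta_++\eta_-$, where $\eta_\pm$ maps sections of $\Omega_k$ to sections of $\Omega_{k\pm1}$; these are the two components of the Levi-Civita connection on $\Omega_k$. For a smooth section $f$ of $\Omega_k$,
\begin{equation}\label{equation:gk}
\|\eta_+f\|^2=\|\eta_-f\|^2-\tfrac{k}{2}(\kappa f,f).
\end{equation}

Let $u=\sum u_k$ be the indicator function of $\mc{Z}$. Since $Xu=0$, we have $\eta_+u_k+\eta_-u_{k+2}=0$ as distributions. Let $\mc{F}\subset\Sigma$ be the closed set where $\kappa$ vanishes to infinite order. The set $\{\kappa=0\}\setminus\mc{F}$ is covered by countably many smooth curves, so each $u_k$ is supported in $\mc{F}$. By Taylor's formula,
\[
\omega:=\sup\{|\kappa(x)| : d(x,\mc{F})\leq\eps\}=O(\eps^N)\qquad\text{for all }N.
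\]

Fix a smooth $\chi\geq0$ on $[0,\infty)$, constant near $0$ and supported in $[0,1)$, with $\int_{\R^2}\chi(|y|)\,\dd y=1$. For a section $f$ of $\Omega_k$, set
\[
M_\eps f(x):=\eps^{-2}\int_\Sigma\chi\big(d(x,y)/\eps\big)\,P_{y\to x}f(y)\,\dd y,
\]
where $P_{y\to x}$ is the parallel transport along the short geodesic. If $f\in L^2$ is supported in $\mc{F}$ and $k\geq0$, then
\begin{equation}\label{equation:mollifier}
\begin{split}
\|\eta_\pm M_\eps f-M_\eps\eta_\pm f\|&\leq C(k+1)\,\omega\,\|f\|,\\
\|\eta_\pm M_\eps f\|&\leq C(\eps^{-1}+k\omega)\|f\|,
\end{split}
\end{equation}
with $C$ independent of $k$ and $\eps$. Indeed, integrate by parts in $M_\eps\eta_\pm f$. In the commutator, the terms in which $\chi$ is differentiated cancel exactly, because $\nabla_xd=-P_{y\to x}\nabla_yd$. The other terms contain a covariant derivative, in $x$ or in $y$, of $P_{y\to x}$. This derivative is the holonomy of an infinitesimally thin triangle along the segment $[x,y]$, so it is $O((k+1)\eps\omega)$ when $y\in\mc{F}$ and $d(x,y)\leq\eps$. Both bounds now follow from Schur's test.

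Put $f_k:=M_\eps u_k$, which is supported in the $\eps$-neighborhood of $\mc{F}$. By \eqref{equation:gk} and \eqref{equation:mollifier},
\[
\|\eta_-f_k\|\leq\|\eta_+f_k\|+C\sqrt{k\omega},\qquad
\|\eta_+f_k\|\leq\|\eta_-f_{k+2}\|+C(k+1)\omega.
\]
As $\sum\|u_k\|^2<\infty$, there is an even $n\in[0,2\eps^{-4}]$ with $\|u_n\|\leq C\eps^2$. Summing the inequalities above and using \eqref{equation:mollifier} once more, we get
\[
\|\eta_-f_0\|\leq\|\eta_-f_n\|+C(n+1)^2\sqrt\omega\leq C\eps+C\eps^{-8}\sqrt{\omega}\longrightarrow 0
\]
as $\eps\to0$. Since $f_0\to u_0$, we obtain $\eta_-u_0=0$. So $u_0$ is holomorphic, hence constant. It vanishes on the non-empty open set $\{\kappa\neq0\}$, and therefore $\mu(\mc{Z})=\int u_0\,\dd\mu=0$.
\end{proof}

\subsection{Metrics without focal points}\label{ssection:focal}

Assume now that $g$ has no focal points. We shall use the following properties, see \cite{Gre54,OSu76,Esc77}.
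\begin{enumerate}[label=(F\arabic*)]
\item The geodesics of $\tS$ which cross a given geodesic at a fixed oriented angle are pairwise disjoint. (The distance to a point is strictly convex along any geodesic avoiding that point.)
\item Two distinct geodesics with the same endpoints bound a flat strip.
\item The Green solutions $r_\pm$ of the Riccati equation $Xr+r^2+\kappa=0$ are bounded Borel functions on $S\Sigma$, smooth along orbits, and satisfy $r_-\leq0\leq r_+$.
\end{enumerate}

The function $\delta:=r_+-r_-$ solves $X\delta=-(r_++r_-)\delta$. If it vanishes at $v$, then $r_\pm$, and hence $\kappa$, vanish along the orbit of $v$. Outside $\mc{Z}$ we may thus define
\begin{equation}\label{equation:weights}
w_+:=-\frac{r_-}{\delta}\geq0,\qquad w_-:=\frac{r_+}{\delta}\geq0.
\end{equation}
These weights satisfy
\begin{equation}\label{equation:weights2}
w_++w_-=1,\qquad X(1/\delta)=w_--w_+ .
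\end{equation}
Along $\gamma_v$, consider the Jacobi fields $J_\pm(t):=\exp\int_0^tr_\pm(\varphi_sv)\,\dd s$. Let $C_t$ be the Jacobi field with $C_t(t)=1$ and $\dot C_t(t)=0$. Then
\begin{equation}\label{equation:horizontal}
C_t=w_+(\varphi_tv)\frac{J_+}{J_+(t)}+w_-(\varphi_tv)\frac{J_-}{J_-(t)}.
\end{equation}

We say that $\gamma_v$ is \emph{regular} if $J_\pm(t)\to\infty$ as $t\to\pm\infty$. Outside $\mc{Z}$, neither $r_+$ nor $r_-$ vanishes identically on an orbit. Lemma \ref{lemma:flat} and Poincar\'e recurrence therefore show that almost every geodesic is regular. On a regular geodesic, $J_+/J_-$ increases from $0$ to $\infty$. Moreover, for $a,b>0$ the function $aJ_++bJ_-$ attains its minimum, so it is a positive multiple of some $C_t$.

\section{Proof of Theorem \ref{theorem:main}}\label{section:proof}

In this section $g_1,g_2$ have no conjugate points and $\mc{L}_{g_1}=\mc{L}_{g_2}$. The theorem reduces to two statements.

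\begin{proposition}\label{proposition:focal}
If $g_1$ has no focal points, there is a $\Gamma$-equivariant isometry from $(\tS,g_1)$ onto $(\tS,g_2)$.
\end{proposition}

\begin{proposition}\label{proposition:anosov}
If $g_1$ is Anosov, then so is $g_2$.
\end{proposition}

In \S\ref{ssection:phi}--\ref{ssection:crossing} we assume that $g_1$ has no focal points, and objects without a subscript refer to $g_1$.

\subsection{The correspondence between geodesics}\label{ssection:phi}

For $\gamma\in\mc{G}_1$, let $\phi(\gamma)\in\mc{G}_2$ be the leftmost geodesic with the same endpoints as $\gamma$. The map $\phi$ is Borel and $\Gamma$-equivariant.

\begin{proposition}\label{proposition:phi}
The map $\phi$ is an isomorphism of measure spaces from $(\mc{G}_1,m_1)$ to $(\mc{G}_2,m_2)$, modulo null sets. At almost every $\gamma$ it is differentiable, and its differential $D$ has the following properties:
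\begin{enumerate}[label=\emph{(\roman*)}]
\item the Jacobi fields $Y_\pm:=DJ_\pm$ are positive on all of $\phi(\gamma)$;
\item $D$ preserves the Wronskian.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\gamma$ be non-flat. There are $t_1,t_2$ such that $C_{t_1},C_{t_2}$ are independent, since otherwise $C_0$ would be constant. For $j=1,2$, let $\theta_j$ be the angle at which a geodesic near $\gamma$ crosses the perpendicular to $\gamma$ at $\gamma(t_j)$. The differential of $\theta_j$ at $\gamma$ is $J\mapsto\pm\dot J(t_j)$, whose kernel is $\R C_{t_j}$. Hence $p:=(\pm\theta_1,\pm\theta_2)$ is a system of coordinates on a square around $\gamma$, which we take free of flat geodesics. By (F1) and (F2), the geodesics on a coordinate line are disjoint and have different pairs of endpoints. We choose the signs so that they move to the left when either coordinate increases. By (G2), their images under $\phi$ do the same.

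Pick two disjoint $g_2$-geodesics crossing $\phi(\gamma)$ from right to left. After shrinking the square, they cross the images of all its elements. Since $g_2$ has no conjugate points, the positions $q_1,q_2$ of the two crossing points are smooth coordinates on the relevant open subset of $\mc{G}_2$. Each function $h=q_j\circ\phi$ is non-decreasing in both variables. For almost every $p$, the monotone function $s\mapsto h(p+(s,s))$ has a finite derivative at $0$. As
\[
h(p-(s,s))\leq h(p')\leq h(p+(s,s))\qquad\text{when }|p'-p|_\infty\leq s,
\]
we get $h(p')-h(p)=O(|p'-p|)$ at such points. By Stepanov's theorem \cite[3.1.9]{Fed69}, $h$ is differentiable almost everywhere. In view of Lemma \ref{lemma:flat}, so is $\phi$.

Any $g_2$-geodesic with the endpoints of $p$ lies between the images of $p\pm(s,0)$ for all small $s>0$. So it is unique if $\phi$ is continuous at $p$. Thus, for almost every $\gamma$, the fibers of $e_1$ and $e_2$ over $e_1(\gamma)$ are $\{\gamma\}$ and $\{\phi(\gamma)\}$. Theorem \ref{theorem:current} now shows that $\phi$ is a measure isomorphism. By the area formula \cite[3.1.8, 3.2.5]{Fed69}, at almost every point $D$ multiplies the Wronskian by $\pm1$.

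Let $\gamma$ be such a point, and assume it is regular. The field $C_t$ is tangent to a curve of geodesics perpendicular to a fixed one and moving to the left. Their images stay weakly to the left of $\phi(\gamma)$, so $DC_t\geq0$ everywhere. Hence $aY_++bY_-\geq0$ for all $a,b>0$, and so $Y_\pm\geq0$. A non-zero Jacobi field changes sign at each of its zeros, which gives (i).

Suppose that $D$ reverses the Wronskian. Then $Y_+/Y_-$ has negative derivative, so for some $a>0$ the field $Y_+-aY_-$ has a zero with negative derivative. The field $J_+-aJ_-$ has a zero with positive derivative. Moving $\gamma$ slightly in this direction, we obtain a geodesic which crosses $\gamma$ from right to left and whose image crosses $\phi(\gamma)$ from left to right. This is impossible, and (ii) follows.
\end{proof}

\subsection{An inequality along orbits}

Call \emph{monotone section} a $\Gamma$-equivariant Borel map $y:S\tS_1\to\tS$ such that $y(v)\in\phi(\gamma_v)$ for all $v$, and such that the signed $g_2$-distance $\tau_v(t)$ from $y(v)$ to $y(\varphi_tv)$ along $\phi(\gamma_v)$ is non-decreasing in $t$. To such a section we attach functions defined almost everywhere on $S\Sigma_1$:
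\[
T(v):=\dot\tau_v(0),\qquad \lambda_\pm(v):=Y_\pm\big|_{y(v)},\qquad A:=w_+\lambda_++w_-\lambda_-.
\]
Here $J_\pm$ are normalized by $J_\pm(0)=1$ along $\gamma_v$. By \eqref{equation:horizontal}, $A(v)$ is the value of the positive Jacobi field $DC_0$ at $y(v)$. When $T>0$, we also set
\begin{equation}\label{equation:E}
E:=\Big(\frac{T}{\lambda_+\lambda_-}-1-\log\frac{T}{\lambda_+\lambda_-}\Big)+2\Big(\log A-w_+\log\lambda_+-w_-\log\lambda_-\Big).
\end{equation}
Both brackets are non-negative by concavity of the logarithm. For the second one, this uses the signs in \eqref{equation:weights}.

\begin{lemma}\label{lemma:key}
Let $y$ be a monotone section with $T>0$ almost everywhere, and assume that the negative part of $\log(T/A^2)$ is integrable. Then
\[
\int\Big(\log\frac{T}{A^2}+E\Big)\,\dd\mu\leq0 .
\]
If moreover $E=0$ and $\tau_v(t)\equiv t$ for almost every $v$, then $\lambda_+=\lambda_-$ almost everywhere.
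\end{lemma}

\begin{proof}
Fix a typical $v$ and parametrize $\phi(\gamma_v)$ from $y(v)$. Along the orbit we have $\lambda_\pm(\varphi_tv)=Y_\pm(\tau_v(t))/J_\pm(t)$, so that
\[
\log\frac{\lambda_+}{\lambda_-}(\varphi_tv)=\log\frac{Y_+}{Y_-}(\tau_v(t))-\log\frac{J_+}{J_-}(t).
\]
The Wronskian of $J_-,J_+$ is the constant $J_+J_-\delta>0$, and by Proposition \ref{proposition:phi} it is also that of $Y_-,Y_+$. Therefore the first term on the right is non-decreasing in $t$, and for almost every $t$
\begin{equation}\label{equation:ratio}
\frac{\dd}{\dd t}\log\frac{\lambda_+}{\lambda_-}=\delta\Big(\frac{T}{\lambda_+\lambda_-}-1\Big).
\end{equation}
Introduce the almost everywhere finite function
\[
\Phi:=\frac1\delta\log\frac{\lambda_+}{\lambda_-}
\]
on $S\Sigma_1$. By \eqref{equation:ratio} and \eqref{equation:weights2}, its derivative along the orbit is almost everywhere equal to
\[
\frac{T}{\lambda_+\lambda_-}-1+(w_--w_+)\log\frac{\lambda_+}{\lambda_-}=\log\frac{T}{A^2}+E.
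\]
The singular part of this derivative is non-negative, by the monotonicity just noted. Hence, for $t>0$,
\[
\frac{\Phi(\varphi_tv)-\Phi(v)}{t}\geq\frac1t\int_0^t\Big(\log\frac{T}{A^2}+E\Big)(\varphi_sv)\,\dd s .
\]
As $t\to\infty$, the left-hand side tends to $0$ in measure. The integrand on the right has integrable negative part, so by Birkhoff's theorem the right-hand side converges almost everywhere to its conditional expectation on the invariant sets. This expectation is thus non-positive, which proves the inequality.

Assume now that $E=0$ and $\tau_v(t)\equiv t$. Then $\lambda_\pm$ are smooth along the orbit, and both brackets in \eqref{equation:E} vanish on it. The first one and \eqref{equation:ratio} show that $\lambda_+/\lambda_-$ is constant along the orbit. At a minimum of $J_++J_-$ both weights are positive, by \eqref{equation:horizontal}. There the second bracket gives $\lambda_+=\lambda_-$.
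\end{proof}

\subsection{Crossing geodesics}\label{ssection:crossing}

For $0<|\theta|<\pi$ and $v\in S\tS_1$, the geodesics $\phi(\gamma_v)$ and $\phi(\gamma_{R_\theta v})$ meet at a single point $y_\theta(v)$. Their oriented angle $\Theta_\theta(v)$ has the sign of $\theta$. Clearly
\begin{equation}\label{equation:swap}
y_{-\theta}(R_\theta v)=y_\theta(v),\qquad \Theta_{-\theta}(R_\theta v)=-\Theta_\theta(v).
\end{equation}
By (F1) and (G2), $y_\theta$ is a monotone section. We denote the associated functions by $\tau^\theta_v$, $T_\theta$, $A_\theta$, $E_\theta$.

\begin{lemma}\label{lemma:crossing}
Fix $0<|\theta|<\pi$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item Almost everywhere, $(T_{-\theta}\circ R_\theta)\sin\Theta_\theta=A_\theta\sin\theta$. In particular $T_{-\theta}>0$ almost everywhere.
\item There is $C_\theta>0$ such that $|\tau^\theta_v(t)-t|\leq C_\theta$ for all $v,t$. Moreover $\int\tau_v^\theta(t)\,\dd\mu(v)=t$ and $\int T_\theta\,\dd\mu\leq1$.
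\item The functions $\log A_\theta$, $\log T_\theta$ and $\log|\sin\Theta_\theta|$ are integrable.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $v'=R_\theta v$ and consider the curve of geodesics $t\mapsto\gamma_{R_{-\theta}\varphi_tv'}$, which passes through $\gamma_v$. The vector $R_{-\theta}\varphi_tv'$ is parallel along $\gamma_{v'}$, so the tangent to this curve is $\sin\theta\,C_0$. Its image under $D$ takes the value $A_\theta(v)\sin\theta$ at $y_\theta(v)$. This value is the component, normal to $\phi(\gamma_v)$, of the velocity of the crossing point along $\phi(\gamma_{v'})$. That component is $T_{-\theta}(v')\sin\Theta_\theta(v)$.

(ii) Let $t>0$, and let $\sigma_0,\sigma_t$ be the geodesics crossing $\gamma_v$ with angle $\theta$ at times $0$ and $t$. The endpoints of $\gamma_v$ and $\sigma_0$ cut the circle at infinity into four closed arcs. Let $Q(v)\subset\partial^2$ be the set of pairs lying in two opposite arcs. As $v$ ranges over a compact set, $Q(v)$ stays in a compact subset of $\partial^2$. By $\Gamma$-invariance, its measure for $(e_1)_*m_1$ is bounded independently of $v$.

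Consider a pair of endpoints linked with $e_1(\gamma_v)$ and not in $Q(v)\cup Q(\varphi_tv)$. A $g_1$-geodesic with these endpoints meets neither $\sigma_0$ nor $\sigma_t$, and it crosses $\gamma_v([0,t])$ exactly when it lies between them. The same holds for $g_2$, with the images under $\phi$ and the segment $[y_\theta(v),y_\theta(\varphi_tv)]$. By (G2), lying between is the same condition on the endpoints for both metrics. Crofton's formula and Theorem \ref{theorem:current} thus bound $|\tau^\theta_v(t)-t|$.

Since $\tau_v^\theta(t)$ is an additive cocycle, its mean is additive in $t$. It is within $C_\theta$ of $t$, so it equals $t$. Finally, $\int_0^tT_\theta(\varphi_sv)\,\dd s\leq\tau^\theta_v(t)$ gives $\int T_\theta\,\dd\mu\leq1$.

(iii) By (i) and (ii), $A_\theta$ is integrable. To bound it from below, we apply Lemma \ref{lemma:key} to an averaged section. Let $\ell:=2C_\theta$, and let $y^0(v)$ be the point of $\phi(\gamma_v)$ at signed distance $\ell^{-1}\int_0^\ell\tau^\theta_v(s)\,\dd s$ from $y_\theta(v)$. This is a monotone section with $T^0(v)=\tau^\theta_v(\ell)/\ell\geq\frac12$ almost everywhere. It stays at bounded distance from $y_\theta$, so (G3) applied to $DC_0$ gives $A^0\leq CA_\theta$. Hence
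\[
\log\frac{T^0}{(A^0)^2}\geq-\log2-2\log(CA_\theta),
\]
and the right-hand side has integrable negative part. By Lemma \ref{lemma:key}, its integral is non-positive. Therefore $\log A_\theta$ is integrable.

By (i), $T_{-\theta}\circ R_\theta\geq A_\theta|\sin\theta|$. Together with (ii), this shows that $\log T_{-\theta}$ is integrable, and then so is $\log|\sin\Theta_\theta|$ by (i). The same argument applies with $\theta$ replaced by $-\theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition:focal}]
Set
\[
a(\theta):=\int\log T_\theta\,\dd\mu,\qquad b(\theta):=\int\log\frac{\sin\Theta_\theta}{\sin\theta}\,\dd\mu .
\]
By Jensen's inequality and Lemma \ref{lemma:crossing}(ii), $a\leq0$. By \eqref{equation:swap}, $b$ is even. Lemma \ref{lemma:crossing}(i) gives $\int\log A_\theta\,\dd\mu=a(-\theta)+b(\theta)$, so Lemma \ref{lemma:key} reads
\[
a(\theta)-2a(-\theta)-2b(\theta)+\int E_\theta\,\dd\mu\leq0 .
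\]
Adding the same inequality for $-\theta$, we obtain
\begin{equation}\label{equation:final}
0\leq-a(\theta)-a(-\theta)+\int(E_\theta+E_{-\theta})\,\dd\mu\leq4b(\theta).
\end{equation}

We now follow Otal. For $i=1,2$, the pairs of $g_i$-geodesics crossing with a positive angle are parametrized, modulo $\Gamma$, by $S\Sigma_i\times(0,\pi)$. In these coordinates $m_i\times m_i$ is a constant multiple of $\sin\theta\,\dd\theta\,\dd\mu_i$. The map $\phi\times\phi$ is an equivariant measure isomorphism between the two spaces of pairs. So the two constants agree, and $\Theta_\theta(v)$ has the same distribution as $\theta$ under $\sin\theta\,\dd\theta\,\dd\mu$. In particular
\[
\int_0^\pi b(\theta)\sin\theta\,\dd\theta=0 .
\]
By \eqref{equation:final}, for almost every $\theta\in(-\pi,\pi)$ we have $a(\theta)=0$, and $E_\theta=0$ almost everywhere.

For such $\theta$, the equality case of Jensen's inequality gives $T_\theta=1$ almost everywhere. Then $\tau^\theta_v(t)\geq t$ for $t>0$. Since the two sides have the same mean and $\tau_v^\theta$ is monotone, $\tau^\theta_v(t)\equiv t$ for almost every $v$. The second part of Lemma \ref{lemma:key} now says that $Y_+=Y_-$ at $y_\theta(v)$. As $Y_+/Y_-$ is strictly increasing, this characterizes the point $y_\theta(v)$ independently of $\theta$. Call it $y(v)$.

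By \eqref{equation:swap}, $y(R_\theta v)=y(v)$ for almost every $(v,\theta)$. Thus $y(v)$ agrees almost everywhere with a function $\Psi(x)$ of the base point $x$ of $v$, and $\Psi$ is equivariant. The identity $\tau^\theta_v(t)\equiv t$ becomes
\[
d_2(\Psi(x),\Psi(x'))=d_1(x,x')\qquad\text{for almost every }(x,x')\in\tS\times\tS .
\]
Consider the conull set of points $x$ for which this holds for almost every $x'$. The identity holds for any two points of this set, as one sees by letting a third point tend to one of them and using the triangle inequality. So $\Psi$ extends to an equivariant distance-preserving map from $(\tS,g_1)$ to $(\tS,g_2)$. Its image is closed by completeness and open by invariance of domain. Hence $\Psi$ is onto, and it is a smooth isometry by the Myers--Steenrod theorem.
\end{proof}

\subsection{The Anosov property}\label{ssection:anosov}

We now assume that $g_1$ is Anosov. In this subsection, geodesics, distances and Jacobi fields refer to $g_2$ unless otherwise stated.

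Let $\gamma$ be a unit speed geodesic of $\tS$. Let $p(t)$ be the point of the $g_1$-geodesic with the same endpoints which lies on the $g_1$-horocycle through $\gamma(t)$ centered at the forward endpoint. Denote by $\beta(s,t)$ the expansion factor of the unstable bundle of $g_1$ along that geodesic, from $p(s)$ to $p(t)$. It is continuous in $(s,t)$. By (G1), $p(t)$ stays at bounded distance from $\gamma(t)$, and for $s\leq t\leq u$
\begin{equation}\label{equation:beta}
\beta(s,t)\beta(t,u)=\beta(s,u),\qquad C^{-1}e^{c(t-s)}\leq\beta(s,t)\leq Ce^{C(t-s)},
\end{equation}
with $c,C>0$ independent of $\gamma$. Let $B_R(s,t)\subset\mc{G}_2$ be the set of geodesics passing within distance $R$ of both $\gamma(s)$ and $\gamma(t)$. For every large enough $R$,
\begin{equation}\label{equation:volume}
C_R^{-1}\leq\beta(s,t)\,m_2(B_R(s,t))\leq C_R .
\end{equation}
Indeed, the same estimate for $g_1$-geodesics is the volume lemma of Bowen and Ruelle \cite{BR75}. The radius is immaterial there, since two $g_1$-geodesics which are $R$-close along a segment are as close as we wish away from a bounded neighborhood of its ends. It transfers to $g_2$ by (G1) and Theorem \ref{theorem:current}. We fix $R$ such that \eqref{equation:volume} holds for $R$ and $2R$.

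\begin{lemma}\label{lemma:wedge}
If a geodesic $\sigma$ crosses $\gamma$ at $\gamma(0)$ with unoriented angle $\theta\in(0,\pi/2]$, then $d(\gamma(t),\sigma)>R$ for all $t\geq C(1+|\log\theta|)$.
\end{lemma}

\begin{proof}
Let $\sigma(0)=\gamma(0)$, and suppose that $d(\gamma(t),\sigma)\leq R$ with $t\geq1$. Reversing $\sigma$ if necessary, we have $d(\gamma(t),\sigma(t))\leq2R$. Put $x=\gamma(-1)$, $x'=\sigma(-1)$, $z=\gamma(t)$, $z'=\sigma(t)$. Cutting the corners at the crossing point gives
\[
d(x,z)+d(x',z')-d(x,z')-d(x',z)\geq c\theta^2 .
\]
Express the left-hand side by Crofton's formula. A geodesic contributes only if it separates $x$ from $x'$ and $z$ from $z'$, in which case it belongs to $B_{2R}(-1,t)$. By \eqref{equation:volume} and \eqref{equation:beta}, $\theta^2\leq Ce^{-ct}$.
\end{proof}

Let $N(s,t)$ be the norm of the linear map $(J,\dot J)(s)\mapsto(J,\dot J)(t)$ on Jacobi fields along $\gamma$. This map has determinant $1$, so its inverse has the same norm. For $s<t$, let $j(s,t)>0$ be the value at $t$ of the Jacobi field with data $(0,1)$ at $s$. It is also a Jacobi field in $s$, with data $(0,-1)$ at $s=t$. Applying (G3) in each variable gives
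\begin{equation}\label{equation:jN}
j(s,t)\leq N(s,t)\leq Cj(s,t)\qquad\text{for }t-s\geq2.
\end{equation}
In Fermi coordinates along $\gamma$, a nearby geodesic is the graph of a function $n(t)$. The vector $z=(n,\dot n)$ solves the Jacobi equation up to an error $O(|z|^2)$. If $z_{\mathrm{lin}}$ is the solution of the Jacobi equation with the same value at $t_*$, then for $t\geq t_*$, as long as $z$ stays small,
\begin{equation}\label{equation:duhamel}
|z(t)-z_{\mathrm{lin}}(t)|\leq C\int_{t_*}^tN(s,t)|z(s)|^2\,\dd s .
\end{equation}
There is a symmetric estimate for $t\leq t_*$.

\begin{lemma}\label{lemma:growth}
For every $\eps>0$ there is $C_\eps$ such that $N(s,t)\leq C_\eps e^{\eps(t-s)}\beta(s,t)$ for all $\gamma$ and all $s\leq t$.
\end{lemma}

\begin{proof}
The function $\ell\mapsto\sup_\gamma\log(N(0,\ell)/\beta(0,\ell))$ is subadditive and locally bounded. Let $\Lambda$ be its asymptotic slope. We must show that $\Lambda\leq0$, so suppose that $\Lambda>0$. The function $\hat\beta(s,t):=e^{\Lambda(t-s)}\beta(s,t)$ also satisfies \eqref{equation:beta}.

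For large $\ell$, write $f\lesssim h$ if $f\leq e^{o(\ell)}h$, and $f\approx h$ if $f\lesssim h\lesssim f$. For $0\leq s\leq t\leq\ell$ we have $N(s,t)\lesssim\hat\beta(s,t)$. By subadditivity we can choose $\gamma$ with $N(0,\ell)\geq\frac12\hat\beta(0,\ell)$. Since $N$ is submultiplicative, it follows that $N(s,t)\approx\hat\beta(s,t)$ on $[0,\ell]$. By \eqref{equation:jN}, the same holds for $j(s,t)$ when $t-s\geq2$.

Fix $0<\eps\ll\nu\ll1$ and put $\rho:=e^{-\eps\ell}$. From \eqref{equation:duhamel} and a continuity argument we get, for $0\leq t_*\leq t\leq\ell$,
\begin{equation}\label{equation:linear}
|z(t_*)|\,\hat\beta(t_*,t)\lesssim\rho\quad\Longrightarrow\quad|z(t)-z_{\mathrm{lin}}(t)|\lesssim\rho\,|z(t_*)|\,\hat\beta(t_*,t),
\end{equation}
and similarly backwards in time. Let $K:=\hat\beta(0,\ell)^{1/2}$, and choose $t_1<t_0<t_2$ in $(0,\ell)$ with
\[
\hat\beta(0,t_0)=\hat\beta(t_0,\ell)=K,\qquad\hat\beta(0,t_1)=\hat\beta(t_2,\ell)=K^\nu .
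\]
Consider the Jacobi field
\[
Y(t):=\frac{j(0,t)}{j(0,t_0)}+\frac{j(t,\ell)}{j(t_0,\ell)} .
\]
It satisfies $Y(t_0)=2$, $|\dot Y(t_0)|\leq C$ and $Y(t_1)\approx Y(t_2)\approx K^{1-\nu}$. Set $\alpha:=\rho K^{\nu-1}$, and let $\sigma_\pm$ be the geodesics with $z(t_0)=\pm\alpha(Y,\dot Y)(t_0)$.

We claim that the ball of radius $R$ around $\gamma(\ell)$ lies to the right of $\sigma_+$. By \eqref{equation:linear}, the graph $n$ of $\sigma_+$ satisfies $n(t_2)\approx\rho$, and $|\dot n/n-\dot Y/Y|\lesssim\rho$ at $t_2$. Shoot geodesics backwards from $\gamma(\ell)$. By \eqref{equation:linear} and the intermediate value theorem, one of them, say $\sigma'$ with graph $n'$, has $n'(t_2)=n(t_2)$. At $t_2$, the ratio $\dot n'/n'$ differs by $\lesssim\rho$ from the logarithmic derivative of $j(\cdot,\ell)$. Evaluating the Wronskian of $j(\cdot,\ell)$ and $Y$ at $\ell$, we find
\[
\Big(\frac{\dot Y}{Y}-\frac{\partial_tj(t,\ell)}{j(t,\ell)}\Big)\Big|_{t=t_2}=\frac{Y(\ell)}{Y(t_2)\,j(t_2,\ell)}\approx\frac{K}{K^{1-\nu}K^{\nu}}=1 .
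\]
So $\sigma'$ crosses $\sigma_+$ from left to right with an angle $\approx\rho$. It reaches $\gamma(\ell)$ after a time at least $c\nu\ell$. As $\eps\ll\nu$, Lemma \ref{lemma:wedge} proves the claim.

By symmetry, the balls of radius $R$ around $\gamma(0)$ and $\gamma(\ell)$ both lie to the right of $\sigma_+$ and to the left of $\sigma_-$. The region so defined is convex, being an intersection of two half-planes. It meets the perpendiculars to $\gamma$ at $\gamma(t_0)$ and $\gamma(t_0+1)$ in two segments of length $O(\alpha)$. By Lemma \ref{lemma:wedge}, each of these perpendiculars separates the two balls. Hence every geodesic of $B_R(0,\ell)$ crosses both segments, and \eqref{equation:volume} yields
\[
\beta(0,\ell)^{-1}\leq C\,m_2(B_R(0,\ell))\leq C\alpha^2\leq C\hat\beta(0,\ell)^{\nu-1}.
\]
This gives $e^{\Lambda\ell}\leq Ce^{C\nu\ell}$, which is false if $\nu$ is small and $\ell$ is large.
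\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition:anosov}]
By a theorem of Eberlein \cite{Ebe73}, a closed manifold without conjugate points is Anosov if and only if it carries no non-zero normal Jacobi field bounded on $\R$. Suppose that $Y$ is such a field along $\gamma$. Then $Z:=(Y,\dot Y)$ is bounded too.

For large $K$, choose $\ell_\pm>0$ with $\beta(-\ell_-,0)=\beta(0,\ell_+)=K$. Then $\ell_\pm=O(\log K)$, so Lemma \ref{lemma:growth} gives $N(s,t)\leq K^{o(1)}\beta(s,t)$ on $[-\ell_-,\ell_+]$. Consider the geodesics with initial data
\[
z(0)=uZ(0)+\zeta,\qquad |u|\leq K^{-2/3},\quad|\zeta|\leq K^{-7/6}.
\]
They form a set of measure at least $cK^{-11/6}$. We claim that
\begin{equation}\label{equation:bootstrap}
|z(t)-uZ(t)|\leq K^{-9/8}\beta(0,t)\qquad\text{for }0\leq t\leq\ell_+ .
\end{equation}
Indeed, as long as \eqref{equation:bootstrap} holds, \eqref{equation:duhamel} bounds its left-hand side by
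\[
K^{o(1)}\beta(0,t)\big(K^{-7/6}+K^{-4/3}+K^{-9/4}\cdot K\big),
\]
which is strictly smaller than the right-hand side for large $K$. The claim follows by continuity, and the same argument works on $[-\ell_-,0]$.

All these geodesics thus stay $O(K^{-1/8})$-close to $\gamma$ on $[-\ell_-,\ell_+]$, and so belong to $B_R(-\ell_-,\ell_+)$. By \eqref{equation:volume}, $cK^{-11/6}\leq CK^{-2}$. This is a contradiction for large $K$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
If $g_1$ has no focal points, the isometry of Proposition \ref{proposition:focal} descends to an isometry $\psi:(\Sigma,g_1)\to(\Sigma,g_2)$ inducing the identity on $\Gamma$. It is homotopic to the identity, hence isotopic to it since $\Sigma$ is a surface. If $g_1$ is Anosov, so is $g_2$ by Proposition \ref{proposition:anosov}, and we conclude with \cite[Theorem 1.1]{GLP25}.
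\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary}]
The center of $\pi_1(S\Sigma)$ is generated by the fiber, so the conjugacy induces an automorphism of $\Gamma$. By the Dehn--Nielsen theorem, we may pull back $g_2$ by a diffeomorphism so that the conjugacy preserves free homotopy classes of closed geodesics. Every closed $g_2$-geodesic in a class $c$ then has length $\mc{L}_{g_1}(c)$. Therefore $\mc{L}_{g_1}=\mc{L}_{g_2}$, and the lifts of closed $g_2$-geodesics are minimizing.

Closed orbits are dense in $S\Sigma_1$. Indeed, the endpoints of their lifts are dense in $\partial^2$, the map $e_1$ is proper, and almost every geodesic is alone in its fiber (by (F2) and Lemma \ref{lemma:flat}, or by the Anosov property). By conjugacy, closed orbits are dense in $S\Sigma_2$. So all $g_2$-geodesics of $\tS$ are minimizing, $g_2$ has no conjugate points, and Theorem \ref{theorem:main} applies.
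\end{proof}

We close by indicating where the method stops.

\begin{remark}\label{remark:limit}
The proof of Proposition \ref{proposition:focal} depends on the absence of focal points in two essential ways: the sections $y_\theta$ are monotone, and the weights $w_\pm$ are non-negative. If $g_1$ has focal points, one of the weights may become negative, and the second bracket in \eqref{equation:E} then has the wrong sign. We do not know whether Theorem \ref{theorem:main} holds when both metrics have focal points and neither is Anosov.
\end{remark}

\end{document}
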